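\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}

\title{\bf Energy Identity and Bubble Analysis for Stationary $1/2$-harmonic Maps in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

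\begin{abstract}
We consider bounded sequences of stationary $1/2$-harmonic maps $u_k$ from an open subset of $\R^n$, $n\ge1$, into an arbitrary closed smooth submanifold of $\R^m$. Along a subsequence,
$$|(-\Delta)^{1/4}u_k|^2dx\rightharpoonup|(-\Delta)^{1/4}u_\infty|^2dx+\Theta\,\cH^{n-1}\res\Sigma$$
with $\Sigma$ rectifiable. We prove that $\Theta$ is almost everywhere a finite sum of energies of bubbles generated by the sequence. For spheres this gives $\Theta\in2\pi\mathbb N$. Moreover, on almost every line a subsequence splits into the weak limit, the bubbles, and a remainder which tends to zero in $H^{1/2}$, in $W^{1,1}$ and uniformly. We also obtain a uniform $W^{2,1}$ estimate up to the boundary for the harmonic extensions.
\end{abstract}

{\small\noindent{\bf Key words.} Fractional harmonic maps, free boundary, energy identity, defect measure, Hessian estimates.}\par
{\small\noindent{\bf MSC.} 58E20, 35R11, 35B44, 35B65.}

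\tableofcontents

\section{Introduction}

Let $\cN$ be a smooth compact submanifold of $\R^m$ without boundary. Da Lio and Rivi\`ere \cite{DLR1,DLR2} introduced $1/2$-harmonic maps as the critical points, among maps with values in $\cN$, of
\begin{equation}
L(u)=\int_{\R^n}|(-\Delta)^{1/4}u|^2dx .
\end{equation}
They considered the conformal dimension $n=1$. Here $n\ge1$ is arbitrary. If $U$ is the Poisson extension of $u$ to $\R^{n+1}_+=\{X=(x,y):y>0\}$, then $L(u)=\int|\nabla U|^2dX$. We use the extension to localize the problem to an open set $\Omega\subset\R^n$.

\begin{Definition}
Let $u\in L^\infty(\R^n,\R^m)\cap H^{1/2}_{loc}(\Omega)$ satisfy $u(x)\in\cN$ for a.e. $x\in\Omega$. We call $u$ a weak $1/2$-harmonic map in $\Omega$ if
\begin{equation}\label{weak}
\int_{\R^{n+1}_+}\nabla U\cdot\nabla\Phi\,dX=0
\end{equation}
for all $\Phi\in H^1\cap L^\infty$ with compact support in $\Omega\times[0,\infty)$ and $\Phi(x,0)\in T_{u(x)}\cN$ a.e. We call it stationary if in addition
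\begin{equation}\label{stat}
\int_{\R^{n+1}_+}T:D\xi\,dX=0,\qquad T_{ij}=|\nabla U|^2\delta_{ij}-2\,\partial_iU\cdot\partial_jU,
\end{equation}
for all $\xi\in C^1_c(\Omega\times\R,\R^{n+1})$ whose last component vanishes on $\{y=0\}$.
\end{Definition}

Equation \eqref{weak} is the weak form of $(-\Delta)^{1/2}u\perp T_u\cN$, and \eqref{stat} expresses criticality under variations of the domain, see \cite{MS}. Smooth solutions are stationary. For $n=1$ all weak solutions are smooth \cite{DLR2,DLP,Sch}, so that stationarity is automatic. A {\em bubble} is a non-constant $1/2$-harmonic map $\omega\in\dot H^{1/2}(\R,\cN)$.

For $n=1$ the behaviour of bounded sequences is well understood. Da Lio \cite{DL} proved that, for maps into spheres, the energy lost in the limit is exactly the energy of finitely many bubbles; see also \cite{LP}. Da Lio, Laurain and Rivi\`ere \cite{DLLR} extended this to closed targets. Jost, Liu and Zhu \cite{JLZ} proved the energy identity and the absence of necks for free boundary harmonic maps from surfaces.

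For $n\ge2$ the energy concentrates on a set of dimension $n-1$. Millot and Sire \cite{MS} proved the rectifiability of the defect measure for the fractional Ginzburg--Landau approximation, following Lin \cite{Lin}. Das, Hyder and Sire \cite{DHS} showed, for a parabolic version, that a non-zero defect produces at least one bubble. To our knowledge, it was not known whether the bubbles account for the whole defect when $n\ge2$.

For classical stationary harmonic maps the energy identity is due to Lin and Rivi\`ere \cite{LR} for spheres and to Naber and Valtorta \cite{NV2} in general. The interior $W^{2,1}$ estimate for general targets was obtained very recently by Dai, Wang and Wang \cite{DWW} and by Li \cite{Li}. These interior results do not cover our problem, in which all the concentration takes place on the free boundary and the reflection across $\cN$ is not an isometry.

Our main result extends the theorem of \cite{DL} to all dimensions and all closed targets.

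\begin{Theorem}\label{main}
Let $u_k$ be stationary $1/2$-harmonic maps in $\Omega$, bounded in $L^\infty(\R^n)$ and in $H^{1/2}_{loc}(\Omega)$. After passing to a subsequence, the following holds.
\begin{enumerate}
\item There are a weak $1/2$-harmonic map $u_\infty$, a relatively closed $(n-1)$-rectifiable set $\Sigma\subset\Omega$ of locally finite measure, and $\Theta\colon\Sigma\to(0,\infty)$, such that $u_k\to u_\infty$ in $C^\infty_{loc}(\Omega\setminus\Sigma)$ and, as Radon measures in $\Omega$,
\begin{equation}\label{defect}
|(-\Delta)^{1/4}u_k|^2dx\rightharpoonup|(-\Delta)^{1/4}u_\infty|^2dx+\Theta\,\cH^{n-1}\res\Sigma .
\end{equation}
\item Fix a unit vector $e$. For a.e. $z\in e^\perp$ the line $\ell_z=z+\R e$ meets $\Sigma$ transversally, in a set which is locally finite in $\Omega$. Moreover there is a subsequence, depending on the line, with the following properties. For every $a=z+t_ae\in\Sigma$ there are bubbles $\omega^{a,1},\dots,\omega^{a,J_a}$, centres $t_k^{a,j}\to t_a$ and scales $\lambda_k^{a,j}\to0$ such that
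\begin{equation}\label{identity}
\Theta(a)=\sum_{j=1}^{J_a}L(\omega^{a,j}),
\end{equation}
\begin{equation}\label{sep}
\frac{\lambda_k^{a,i}}{\lambda_k^{a,j}}+\frac{\lambda_k^{a,j}}{\lambda_k^{a,i}}+\frac{|t_k^{a,i}-t_k^{a,j}|}{\lambda_k^{a,j}}\to\infty\qquad(i\ne j),
\end{equation}
and, if $\bn(a)$ is a unit normal to $\Sigma$ at $a$,
\begin{equation}\label{blow}
u_k\big(z+t_k^{a,j}e+\lambda_k^{a,j}x\big)\rightharpoonup\omega^{a,j}\Big(\frac{x\cdot\bn(a)}{e\cdot\bn(a)}\Big)\quad\text{in }H^{1/2}_{loc}(\R^n).
\end{equation}
For every compact interval $I$ with $z+Ie\subset\Omega$,
\begin{equation}\label{strong}
(u_k-u_\infty)(z+te)-\sum_{t_a\in I}\sum_{j=1}^{J_a}\Big[\omega^{a,j}\Big(\frac{t-t_k^{a,j}}{\lambda_k^{a,j}}\Big)-\omega^{a,j}(\infty)\Big]\to0
\end{equation}
in $H^{1/2}(I)\cap W^{1,1}(I)\cap L^\infty(I)$.
\item For $\cH^{n-1}$-a.e. $a\in\Sigma$ the energy identity \eqref{identity} holds, with bubbles obtained from the sequence as in \eqref{sep} and \eqref{blow}.
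\end{enumerate}
\end{Theorem}

The first part follows known arguments and is included for completeness. The new content is in the other two parts for $n\ge2$. For $n=1$ there is only one line, and we recover the results for manifold-valued maps in \cite{DL,DLLR}. We make no claim about non-stationary weak solutions when $n\ge2$.

\begin{Corollary}\label{sphere}
If $\cN={\mathcal S}^{m-1}$, $m\ge2$, then $\Theta/2\pi$ is a positive integer $\cH^{n-1}$-a.e. on $\Sigma$.
\end{Corollary}

Every positive integer $j$ occurs. Indeed, the maps
\begin{equation}\label{example}
u_k(x)=\Big(\frac{kx_n-i}{kx_n+i}\Big)^j\in{\mathcal S}^1
\end{equation}
give $\Sigma=\{x_n=0\}$ and $\Theta=2\pi j$.

Our second result is an a priori estimate. For $x\in\R^n=\R^n\times\{0\}$ let $B_r(x)$ be the ball of $\R^{n+1}$, $B_r^+(x)$ its upper half, and $D_r(x)=B_r(x)\cap\R^n$. The centre is omitted when it is $0$.

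\begin{Theorem}\label{W21}
Let $u$ be a stationary $1/2$-harmonic map in $D_2$ with $\int_{B_2^+}|\nabla U|^2\le\Lambda$. Then $U\in W^{2,1}(B_1^+)$, $u\in W^{1,1}(D_1)$, and
$$\int_{B_1^+}|\nabla^2U|\,dX+\int_{D_1}|\nabla u|\,dx\le C(n,\cN,\Lambda).$$
\end{Theorem}

By \eqref{example}, the exponent $1$ cannot be increased in either term.

Both theorems come from one estimate on the Jones numbers $\beta(x,r)$, which measure how far the energy in $B_r(x)$ is from lying on an $(n-1)$-plane. The proof has three steps.

1. The balls in which $\beta$ is not small satisfy a packing estimate (Lemma \ref{pack}). This is a variant of the best approximation argument of Naber and Valtorta \cite{NV1}.

2. Where $\beta$ is small it decays, up to an average of its values at smaller scales (Lemma \ref{decay}). We argue by blow-up, in the spirit of Allard \cite{All1}. A Pohozaev inequality excludes a logarithmic singularity of the linearized map. The splitting of the energy into tangential, angular and radial parts in this inequality is the one used in \cite{NV2,DWW,Li}.

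3. Summing over all balls, we find that {\em every} positive power of $\beta$ is summable over the balls where energy concentrates (Theorem \ref{flat}). The power $1$ gives Theorem \ref{W21}; compare the sum of square roots of shell energies in \cite{DWW}. The power $1/2$ shows that the necks carry neither energy nor oscillation. As in \cite{Lin,LR}, this last argument takes place on two-dimensional slices.

Section 2 contains the regularity tools and the first part of Theorem \ref{main}. Section 3 contains the estimate on $\beta$ and Theorem \ref{W21}. Section 4 completes the proof of Theorem \ref{main}. The decay lemma is proved in the Appendix.

\section{Compactness}

We put $d=n-1$. A {\em plane} is an affine hyperplane of $\R^n$, so it has codimension two in $\R^{n+1}$. In coordinates adapted to a plane $P$ we write
$$X=(z,w),\quad z\in\R^d,\quad w=(t,y),\quad P=\{w=0\},\quad \partial_\vartheta=t\partial_y-y\partial_t .$$
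If $n=1$, a plane is a point and functions of $z$ are constants.

A {\em solution} in $B_R^+(x)$ is the extension $U$ of a stationary $1/2$-harmonic map in $D_R(x)$, with finite energy in $B_R^+(x)$. Let $\mu=|\nabla U|^2dX\res\{y>0\}$, and set
$$\theta(x,r)=r^{-d}\mu(B_r(x)),\qquad \alpha(x,r)^2=r^{-d-2}\int_{B_r(x)}y^2d\mu,$$
$$\beta(x,r)^2=\min_{P}\ r^{-d-2}\int_{B_r(x)}\dist(X,P)^2d\mu .$$
These quantities are scale invariant, and $\alpha\le\beta\le\theta^{1/2}$. Since solutions are harmonic, $\alpha$ passes to the limit along weakly convergent sequences of bounded energy.

\begin{Lemma}\label{mono}
Let $U$ be a solution in $B_R^+(x)$.

{\rm(i)} The function $r\mapsto\theta(x,r)$ is nondecreasing, and
$$2\int_{B_R^+(x)}|X-x|^{-d-2}|(X-x)\cdot\nabla U|^2dX\le\theta(x,R).$$

{\rm(ii)} The function $r\mapsto r\beta(x,r)$ is nondecreasing.

{\rm(iii)} Use coordinates adapted to a plane $P$. Let $\psi=\psi(z)$ be smooth, and let $\phi=\phi(|w|)\ge0$ be Lipschitz and nonincreasing, with $\psi\phi$ compactly supported in $B_R(x)$. Then, integrating over $\{y>0\}$,
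\begin{multline}\label{poho}
\int\psi^2\phi\,|\nabla_zU|^2+\int\psi^2|w||\phi'|\Big(|\nabla U|^2-2|\nabla_zU|^2-2\frac{|\partial_\vartheta U|^2}{|w|^2}\Big)\\
\le4\int|\nabla\psi|^2\phi\,|w|^2d\mu .
\end{multline}
In particular, if $x\in P$ and $3r\le R$, then
\begin{equation}\label{cacc}
\int_{B_r^+(x)}|\nabla_zU|^2\le Cr^{-2}\int_{B_{3r}(x)}|w|^2d\mu .
\end{equation}
\end{Lemma}

\pf{Proof of Lemma \ref{mono}.}
For (i) and (ii) let $x=0$, and let $h\equiv1$ or $h=\dist(\cdot,P)^2$. Take a smooth nonincreasing cutoff $\gamma_0$, equal to $1$ near $0$ and supported in $[0,1)$. Put $\gamma(s)=\gamma_0(s/r)$ and $\Gamma(s)=\int_s^\infty s'\gamma(s')ds'$, both evaluated at $s=|X|$. We test \eqref{stat} with $\xi=\gamma hX+\Gamma\nabla h$. The terms of $D\xi$ containing $\nabla h$ form an antisymmetric matrix, and $\operatorname{tr}T=d|\nabla U|^2$. Hence
$$r^{d+1}\frac{d}{dr}\Big(r^{-d}\int h\gamma\,d\mu\Big)=2\int h\frac{|\gamma'|}{|X|}|X\cdot\nabla U|^2+\int\Gamma\,T:D^2h .$$
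For $h=|w|^2$ we have $T:D^2h=4|\nabla_zU|^2\ge0$. We let $\gamma_0\to1_{[0,1)}$. The choice $h=1$ gives (i), and the other choice gives (ii) after minimizing over $P$.

For (iii) we test with $\xi=\psi^2\phi\,(0,w)$, which is allowed by approximation. If $\partial_{|w|}$ is the radial derivative in $w$, then
$$T:D\xi=2\psi^2\phi|\nabla_zU|^2+\psi^2|w||\phi'|\big(2|\partial_{|w|}U|^2-|\nabla U|^2\big)-4\psi\phi|w|\,\partial_{|w|}U\cdot\partial_{\nabla\psi}U .$$
Young's inequality gives \eqref{poho}. Cutoffs between $r$ and $2r$ give \eqref{cacc}.\fin

We use the following theorem of Scheven \cite{Sch}, together with the higher regularity in \cite{GJ}: {\em there is $\eps(n,\cN)>0$ such that a solution with $\theta(x,r)\le\eps$ is smooth up to the flat boundary near $x$.} We need a quantitative form in which only $\alpha$ appears on the right.

\begin{Lemma}[$\eps$-regularity]\label{epsreg}
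There is $\eps_0=\eps_0(n,\cN)>0$ such that a solution in $B_r^+(x)$ with $\theta(x,r)\le\eps_0$ is smooth up to the flat boundary in $B^+_{r/2}(x)$, and
$$\sup_{B^+_{r/2}(x)}r^j|\nabla^jU|\le C_j\,\alpha(x,r)\qquad(j\ge1).$$
\end{Lemma}

\pf{Proof of Lemma \ref{epsreg}.}
Let $x=0$ and $r=1$. By monotonicity, $\theta(x',s)\le C\eps_0$ for $|x'|\le7/8$ and $s\le1/8$. The mean value property and the Poincar\'e inequality give
\begin{equation}\label{near}
y|\nabla U|+\dist(U,\cN)\le C\sqrt{\eps_0}\quad\text{in }B^+_{7/8}.
\end{equation}
Thus $U$ stays in a tubular neighbourhood of $\cN$, which we may regard as a subset of a flat torus. By Scheven's theorem $U$ is smooth up to $D_{7/8}$.

Let $\pi_\cN$ be the nearest point projection. On $\{y=0\}$ the map $\pi_\cN(U)$ satisfies a homogeneous Neumann condition, and $U-\pi_\cN(U)$ a homogeneous Dirichlet condition. Their Laplacians are $\pm D^2\pi_\cN(U)(\nabla U,\nabla U)$. We extend the first map evenly and the second oddly. Their sum $\tilde U$ is a $C^{1,1}_{loc}$ extension of $U$, with
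\begin{equation}\label{refl}
\tilde U(x,-y)=2\pi_\cN(U(x,y))-U(x,y),\qquad|\Delta\tilde U|\le C|\nabla\tilde U|^2 .
\end{equation}
The quantities $|\nabla\tilde U(x,\pm y)|$ are comparable.

Let $X_0$ maximize $(5/6-|X|)|\nabla\tilde U(X)|$ on $\overline{B_{5/6}}$, and suppose that the maximum is at least $2$. With $s=1/|\nabla\tilde U(X_0)|$ we have $s|\nabla\tilde U|\le2$ on $B_s(X_0)$. By $W^{2,q}$ estimates, $s|\nabla\tilde U|\ge1/2$ on $B_{cs}(X_0)$, where $c=c(n,\cN)$. This ball contains a point with $|y|\ge cs/2$, which contradicts \eqref{near} if $\eps_0$ is small.

Hence $|\nabla\tilde U|\le C$ and $|\Delta\tilde U|\le C|\nabla\tilde U|$ in $B_{4/5}$. By linear theory, on every ball in $B_{4/5}$ the $L^2$ mean of $|\nabla\tilde U|$ controls its supremum on the concentric ball of half the radius. The usual iteration lowers the exponent $2$ to $1/2$. Since $|y|^{-2/3}$ is integrable, H\"older's inequality yields
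$$\sup_{B_{3/4}}|\nabla\tilde U|\le C\Big(\int_{B_{4/5}}|\nabla\tilde U|^{1/2}\Big)^2\le C\alpha(0,1).$$
The higher derivatives are bounded by $W^{2,q}$ and Schauder estimates for the Neumann and Dirichlet problems above.\fin

Recall that for any $H^1$ map, $r^{-d}\int_{B^+_r(x)}|\nabla U|^2\to0$ as $r\to0$ at $\cH^d$-a.e. $x$. In particular the singular set of a solution is $\cH^d$-null.

\pf{Proof of the first part of Theorem \ref{main}.}
{\bf 1.} The extensions $U_k$ are locally bounded in $H^1$ on $\Omega\times[0,\infty)$. Along a subsequence, $u_k\to u_\infty$ weakly-$*$ in $L^\infty(\R^n)$ and strongly in $L^2_{loc}(\Omega)$, and $U_k\to U_\infty$ locally smoothly in $\{y>0\}$. We may also assume that
$$\mu_k\rightharpoonup\mu_\infty=|\nabla U_\infty|^2dX+\nu\quad\text{in }\Omega\times\R .$$
By monotonicity the limit $\Theta(x)=\lim_{r\to0}\mu_\infty(B_r(x))/(c_dr^d)$ exists and is locally bounded, where $c_d$ is the volume of the unit ball of $\R^d$. If $c_d\Theta(x)<\eps_0$, Lemma \ref{epsreg} gives smooth convergence near $x$. So
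$$\Sigma:=\{\Theta>0\}=\{c_d\Theta\ge\eps_0\}$$
is relatively closed, and $\nu=\mu_\infty\res\Sigma$ is locally comparable to $\cH^d\res\Sigma$.

By the fact just recalled, $\nu$ has density $\Theta$ at $\nu$-a.e. point. Preiss's theorem \cite{P} states that a Radon measure whose $d$-density exists and is positive and finite almost everywhere is $d$-rectifiable. Thus $\Sigma$ is rectifiable and $\nu=\Theta\,\cH^d\res\Sigma$.

The map $U_\infty$ satisfies \eqref{weak} away from $\Sigma$. This set has locally finite measure in codimension two, hence zero $H^1$ capacity in $\R^{n+1}$. Multiplying $\Phi$ by capacity cutoffs, we obtain \eqref{weak} in all of $\Omega$.

{\bf 2.} It remains to prove \eqref{defect}. Let $\varphi,\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $\supp\varphi$. Put $g_k=\chi(u_k-u_\infty)$, and let $G_k$ be its extension. The difference $u_k-u_\infty-g_k$ vanishes near $\supp\varphi$ and tends weakly-$*$ to zero. So its $1/4$-Laplacian and the gradient of its extension tend to zero uniformly over $\supp\varphi$.

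Moreover $g_k$ is bounded in $H^{1/2}$ and tends to zero in $L^2$, and the commutator $[(-\Delta)^{1/4},\varphi]$ is bounded on $L^2$. If $\Phi$ is the product of $\varphi$ and a cutoff in $y$, we get
\begin{align*}
\int\varphi\,d\nu&=\lim\int\nabla G_k\cdot\nabla(\Phi G_k)=\lim\int(-\Delta)^{1/4}g_k\cdot(-\Delta)^{1/4}(\varphi g_k)\\
&=\lim\int\varphi\,|(-\Delta)^{1/4}(u_k-u_\infty)|^2 .
\end{align*}
Since $(-\Delta)^{1/4}(u_k-u_\infty)\rightharpoonup0$ in $L^2_{loc}(\Omega)$, this is \eqref{defect}.\fin

\section{Flatness and $W^{2,1}$ estimates}

On the set of balls $B_r(x)$ we introduce the measure
$$d\fm(x,r)=1_{\{\theta(x,r)>\eps_0\}}\frac{dx\,dr}{r^2}.$$
The central estimate of the paper is the following.

\begin{Theorem}\label{flat}
Let $U$ be a solution in $B_8^+$ with $\mu(B_8)\le\Lambda$. For every $p\in(0,1]$,
$$\iint_{B_r(x)\subset B_1}\beta(x,r)^p\,d\fm(x,r)\le C(n,\cN,\Lambda,p).$$
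\end{Theorem}

We need two lemmas. The first one counts the balls in which $\beta$ is not small.

\begin{Lemma}[Packing]\label{pack}
Under the assumptions of Theorem \ref{flat}, for every $\delta>0$,
$$\iint_{B_r(x)\subset B_2}1_{\{\beta(x,r)>\delta\}}\frac{dx\,dr}{r^2}\le C(n,\cN,\Lambda,\delta).$$
\end{Lemma}

\pf{Proof of Lemma \ref{pack}.}
Set
$$J(x,r)=r^{-2d-2}\int_{B_r(x)}\Big(\int_{B^+_{2r}(x)}|(X-x')\cdot\nabla U(X)|^2dX\Big)d\mu(x',y').$$
By Fubini's theorem and Lemma \ref{mono}(i),
\begin{align*}
\iint_{B_r(x)\subset B_2}J\,\frac{dx\,dr}{r^2}&\le C\int_{B_2}\int_0^2\int_{B^+_{3r}(x')}|(X-x')\cdot\nabla U|^2dX\,\frac{dr}{r^{d+3}}\,d\mu(x',y')\\
&\le C\int_{B_2}\theta(x',6)\,d\mu(x',y')\le C\Lambda^2 .
\end{align*}
It suffices to show that $\beta(x,r)>\delta$ implies $J(x,r)\ge c(n,\cN,\Lambda,\delta)>0$.

If not, after scaling there are solutions $U_k$ of bounded energy in $B_2^+$ with $\beta_k(0,1)>\delta$ and $J_k(0,1)\to0$. Note that $\mu_k(B_1)\ge\delta^2$. Let $\bar x_k$ be the barycentre of $x'$ with respect to $\mu_k\res B_1$. Let $\gamma_k$ be the least eigenvalue of $\int_{B_1}(x'-\bar x_k)\otimes(x'-\bar x_k)d\mu_k$. Then
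$$\beta_k(0,1)^2=\gamma_k+\alpha_k(0,1)^2,$$
$$J_k(0,1)\ge\delta^2\int_{B_2^+}|(X-\bar x_k)\cdot\nabla U_k|^2+\gamma_k\int_{B_2^+}|\nabla_xU_k|^2 .$$

{\bf Case 1:} $\gamma_k\to0$ along a subsequence. The gradient of any weak limit vanishes in $B_1^+$ off a vertical hyperplane, hence in all of $B_1^+$. So $\alpha_k(0,1)\to0$ and $\beta_k(0,1)\to0$, a contradiction.

{\bf Case 2:} $\inf\gamma_k>0$. Then $\nabla_xU_k\to0$ and $y\,\partial_yU_k\to0$ in $L^2(B_2^+)$. Let $\zeta$ be a cutoff in $B_2$, equal to $1$ on $B_1$. Testing \eqref{stat} with $\zeta ye_{n+1}$ gives
$$\int\zeta\big(|\partial_yU_k|^2-|\nabla_xU_k|^2\big)=O\Big(\int_{B_2}y\,d\mu_k\Big)\to0 .$$
So $\mu_k(B_1)\to0$, again a contradiction.\fin

For fixed $p\in(0,1]$ define the scale invariant quantity $M(x,r)\in[0,\infty]$ by
$$M(x,r)^p=r^{-d}\iint_{B_s(x')\subset B_{4r}(x)}(s/r)^{p/2}\beta(x',s)^p\,d\fm(x',s).$$
The second lemma is proved in the Appendix.

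\begin{Lemma}[Decay]\label{decay}
There are $C_0>0$ and $\rho_0\in(0,1)$, depending only on $n,\cN,p$, with the following property. For all $\rho\in(0,\rho_0]$ and $\Lambda>0$ there is $\delta>0$ such that every solution in $B^+_{4r}(x)$ with
$$\theta(x,4r)\le\Lambda,\qquad\theta(x,\rho r)>\eps_0,\qquad\beta(x,r)\le\delta$$
satisfies $\beta(x,\rho r)\le C_0\,\rho\,M(x,r)$.
\end{Lemma}

\pf{Proof of Theorem \ref{flat}.}
By monotonicity, $\theta(x,r)\le C\Lambda$ for $|x|\le2$ and $r\le6$. Hence, for $|x'|\le2$ and $r\le s\le2$,
\begin{equation}\label{count}
\big|\{x\in D_s(x'):\theta(x,r)>\eps_0\}\big|\le\frac1{\eps_0r^d}\int_{D_s(x')}\mu(B_r(x))\,dx\le Crs^d .
\end{equation}
For $0<\tau<p/4$ and $1\le R\le2$ put
$$F(R)=\iint_{B_r(x)\subset B_R}r^\tau\beta(x,r)^p\,d\fm(x,r).$$
This is finite by \eqref{count}, because $\beta$ is bounded. All constants below are independent of $\tau$.

Let $1\le R<R'\le2$ and $\rho\le\rho_0$. Let $\delta$ be given by Lemma \ref{decay} for the energy bound $C\Lambda$. We write $r=\rho s$ and split the balls in $F(R)$ into three classes.

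The balls with $4s>R'-R$ contribute at most $C(\rho)/(R'-R)$. For all the others, $B_{4s}(x)\subset B_{R'}$. Among them, those with $\beta(x,s)>\delta$ contribute at most $C(\rho,\delta)$, by Lemma \ref{pack}. By Lemma \ref{decay}, the remaining balls contribute at most
$$(C_0\rho)^p\iint_{B_{4s}(x)\subset B_{R'}}s^\tau M(x,s)^p\,1_{\{\theta(x,\rho s)>\eps_0\}}\frac{dx\,ds}{\rho s^2}.$$
We insert the definition of $M$ and integrate first in $x$. Given the inner ball $B_{s'}(x')$ and $s\ge s'/4$, the admissible points $x$ form a set of measure at most $C\rho s^{d+1}$, by \eqref{count}. So the last expression is at most
$$C\rho^p\iint_{B_{s'}(x')\subset B_{R'}}\beta(x',s')^p\Big(\int_{s'/4}^\infty s^\tau\Big(\frac{s'}{s}\Big)^{p/2}\frac{ds}s\Big)d\fm(x',s')\le C'\rho^pF(R'),$$
where $C'$ does not depend on $\rho$. We fix $\rho$ with $C'\rho^p\le1/4$ and obtain
$$F(R)\le\tfrac14F(R')+\frac{C}{R'-R}.$$
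Iterating along $R_i=2-2^{-i}$ gives $F(1)\le C$. Finally we let $\tau\to0$.\fin

We now turn this into an estimate for the derivatives. For $X=(x,y)\in B_{1/4}^+$ define
$$r(x)=\sup\big(\{0\}\cup\{r\in(0,1/4]:\theta(x,r)\le\eps_0\}\big),\qquad\fr(X)=\max\{y,r(x)\},$$
$$\cA(X)=\fr(X)\,|\nabla U(X)|+\fr(X)^2\,|\nabla^2U(X)| .$$

\begin{Corollary}\label{point}
Under the assumptions of Theorem \ref{flat},
\begin{equation}\label{Aalpha}
\cA(X)\le C\alpha(x,2\fr(X))\le C(n,\cN,\Lambda)\quad\text{in }B^+_{1/4},
\end{equation}
and for every $p\in(0,1]$,
\begin{equation}\label{Ap}
\int_{B^+_{1/4}}\cA^p\,\fr^{-2}\,dX\le C(n,\cN,\Lambda,p).
\end{equation}
\end{Corollary}

\pf{Proof of Corollary \ref{point}.}
If $y<r(x)/2$, then \eqref{Aalpha} follows from Lemma \ref{epsreg} in $B_{r(x)}(x)$. Otherwise $\fr/2\le y\le\fr$, and it follows from the interior estimates for harmonic functions in $B_{y/2}(X)$.

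Where $r(x)=1/4$, the integrand in \eqref{Ap} is bounded. If $r(x)<1/4$, then $\theta(x,s)>\eps_0$ for all $s>r(x)$. By \eqref{Aalpha},
$$\cA^p\fr^{-2}\le C\int_{2\fr}^{3\fr}\beta(x,s)^p\frac{ds}{s^3}.$$
A given $s$ occurs here only for $y\le s/2$. So the integral of the left side in $y$ is at most $C\int_{r(x)}^{3/4}\beta(x,s)^ps^{-2}ds$. We integrate in $x$ and apply Theorem \ref{flat}.\fin

\pf{Proof of Theorem \ref{W21}.}
We have $|\nabla^2U|\le\cA\,\fr^{-2}$. So \eqref{Ap} with $p=1$ bounds $\nabla^2U$ in $L^1$ near every point of $\overline{D_1}$, after scaling. Interior estimates cover the rest of $B_1^+$. The trace of $\nabla_xU\in W^{1,1}(B_1^+)$ is $\nabla u$, and the trace inequality bounds it in $L^1(D_1)$.\fin

\section{Bubbles and neck-regions}

We return to the sequence of Theorem \ref{main}. We take $e=e_n$ and write $X=(z,w)$, $w=(t,y)$, as before; these coordinates need not be adapted to $\Sigma$. The unit normal $\bn$ is chosen so that $\kappa:=\bn\cdot e\ge0$. The area formula reads
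\begin{equation}\label{area}
\int_\Sigma g\,\kappa\,d\cH^d=\int_{\R^d}\sum_{a\in\Sigma\cap\ell_z}g(a)\,dz .
\end{equation}
Hence a.e. line $\ell_z$ meets $\Sigma$ in a locally finite set and avoids $\{\kappa=0\}$. It also avoids any prescribed $\cH^d$-null set, in particular the singular sets of all the $u_k$.

The next three lemmas select good lines. For $n=1$ they are immediate from Section 2 and Corollary \ref{point}, so in their proofs $d\ge1$.

\begin{Lemma}\label{tilt}
For every $\xi\in C_c(\Omega\times\R,\R^n)$,
$$\limsup_{k\to\infty}\int_{\R^{n+1}_+}|\partial_\xi(U_k-U_\infty)|^2dX\le\int(\xi\cdot\bn)^2d\nu .$$
\end{Lemma}

\pf{Proof of Lemma \ref{tilt}.}
Along a subsequence, the matrices $\partial_i(U_k-U_\infty)\cdot\partial_j(U_k-U_\infty)\,dX$ converge to $Q\nu$, where $Q\ge0$ has trace $1$. At $\nu$-a.e. $a$, the blow-ups of $\mu_\infty$ converge to $\Theta(a)\cH^d\res T_a\Sigma$. For a unit vector $v\in T_a\Sigma$, inequality \eqref{cacc} then gives
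$$\int_{B_r(a)}Q(v,v)\,d\nu\le Cr^{-2}\int_{\overline{B_{3r}(a)}}\dist(X,a+T_a\Sigma)^2d\mu_\infty=o(r^d).$$
Hence $Q(a)v=0$ at Lebesgue points of $Q$. So $Q(\xi,\xi)\le(\xi\cdot\bn)^2$ holds $\nu$-a.e.\fin

The second lemma adapts Allard's constancy argument \cite{All2}, which was used for harmonic maps in \cite{Lin}.

\begin{Lemma}\label{slice}
Along a subsequence, for a.e. $z$, as measures on $(\Omega\cap\ell_z)\times[0,\infty)$,
\begin{equation}\label{sliceconv}
|\nabla U_k(z,w)|^2dw\rightharpoonup|\nabla U_\infty(z,w)|^2dw+\sum_{a\in\Sigma\cap\ell_z}\frac{\Theta(a)}{\kappa(a)}\,\delta_a .
\end{equation}
\end{Lemma}

\pf{Proof of Lemma \ref{slice}.}
Fix $0\le\zeta\in C_c^\infty(\Omega\times\R)$. Let $f_k(z)$ and $f_\infty(z)$ be the integrals of $\zeta$ against the two sides of \eqref{sliceconv}. By \eqref{area}, the measures $f_k\,dz$ converge to a measure whose absolutely continuous part is $f_\infty dz$. It is enough to prove that $f_k\to f_\infty$ in measure. A diagonal argument over countably many $\zeta$ then gives the lemma.

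Fix $\gamma>0$. Compact subsets of $\{\kappa=0\}$ have compact null projections to $\R^d$. So there is a smooth $\chi\colon\R^d\to[0,1]$ with
$$|\{\chi\ne1\}|<\gamma,\qquad\int_{\{\kappa=0\}}\chi\zeta\,d\nu<\gamma^4 .$$
For $i\le d$ we approximate $-\bn_i/\kappa$ in $L^2(\kappa^2\chi\zeta\nu)$ by a smooth function $b_i$. In this way the fields $\xi_i=e_i+b_ie_n$ satisfy
$$\int\chi\zeta\,(\xi_i\cdot\bn)^2d\nu<2\gamma^4 .$$
Put $h_k=\chi f_k$. Testing \eqref{stat} with $\psi(z)\chi\zeta\xi_i$ gives, in $\R^d$,
$$\nabla h_k=\operatorname{div}F_k+g_k,\qquad F_k^{ij}=2\int\chi\zeta\,\partial_{\xi_i}U_k\cdot\partial_jU_k\,dw,$$
where $g_k$ is bounded in $L^1$. Define $F_\infty$ in the same way from $U_\infty$. Since $\nabla U_k\to\nabla U_\infty$ a.e. and is locally bounded in $L^2$, the mixed products of $\nabla(U_k-U_\infty)$ and $\nabla U_\infty$ tend to zero in $L^1_{loc}$. Lemma \ref{tilt} and the Cauchy--Schwarz inequality therefore give
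$$\limsup_k\|F_k-F_\infty\|_{L^1}\le C\gamma^2,$$
with $C$ independent of $\gamma$.

Let $\eta_s$ be a radial mollifier, and let $\Gamma$ be the fundamental solution of $\Delta$ in $\R^d$. Then
$$h_k-h_k*\eta_s=\Delta^{-1}\operatorname{div}\operatorname{div}(F_k-F_k*\eta_s)+(\nabla\Gamma-\nabla\Gamma*\eta_s)*g_k .$$
The kernel in the last term has $L^1$ norm at most $Cs$. The operator $\Delta^{-1}\operatorname{div}\operatorname{div}$ is of weak type $(1,1)$; to apply this, we mollify the identity once more and pass to the limit a.e. We obtain
$$\limsup_{s\to0}\ \limsup_{k\to\infty}\ |\{|h_k-h_k*\eta_s|>\gamma\}|\le C\gamma .$$
For fixed $s$, the functions $h_k*\eta_s$ converge uniformly as $k\to\infty$. Their limits tend a.e. to $\chi f_\infty$ as $s\to0$. Hence $\limsup_k|\{|f_k-f_\infty|>2\gamma\}|\le C\gamma$, and $\gamma$ is arbitrary.\fin

We cover $\Omega$ by countably many discs $D_{R_i/4}(x_i)$ with $\overline{D_{8R_i}(x_i)}\subset\Omega$. In each half ball $B^+_{R_i/4}(x_i)$ we have, by scaling, the functions $\fr_k$ and $\cA_k$ of Corollary \ref{point}.

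\begin{Lemma}\label{good}
For a.e. $z$ there is a further subsequence with the following properties.

{\rm(i)} On the slice $\{z\}\times\R^2_+$ of each of these half balls, $\int\cA_k^{1/2}\fr_k^{-2}dw$ is bounded.

{\rm(ii)} Let $a\in\Sigma\cap\ell_z$, let $p_k\in\ell_z$ tend to $a$, and let $\lambda_k\to0$. Then every subsequential limit $W$ of $U_k(p_k+\lambda_kX)$ is invariant under translations along $T_a\Sigma$.
\end{Lemma}

\pf{Proof of Lemma \ref{good}.}
Let $f_k^i(z)$ be the integral in (i) for the $i$-th half ball. By \eqref{Ap}, $\int f_k^i\,dz\le M_i$ for some constant $M_i>0$.

Let $E(a)$ be the orthogonal projection of $\R^n$ onto $T_a\Sigma$, and let the compact sets $K_i$ exhaust $\Omega$. Choose matrix fields $E_i\in C_c(\Omega\times\R)$ with
$$\int|E_i-1_{K_i}E|^2d\nu\le4^{-i},\qquad\int_{\R^{n+1}_+}|\nabla_xU_\infty\,E_i|^2dX\le4^{-i}.$$
The second condition is achieved by a cutoff in $y$. Then $E_i\to E$ $\nu$-a.e., hence at all points of $\Sigma\cap\ell_z$ for a.e. $z$. Put
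$$h_k^i(z)=\int_{\R^2_+}y^{-n-1}\Big(\int_{B_{y/2}(z,w)}|\nabla_xU_k\,E_i|^2dX'\Big)dw .$$
Fubini's theorem and Lemma \ref{tilt} give $\limsup_k\int h_k^i\,dz\le C4^{-i}$. If $I_k\to\infty$ slowly enough, the functions
$$S_k=\sum_{i\le I_k}\big(2^ih_k^i+2^{-i}f_k^i/M_i\big)$$
are bounded in $L^1(\R^d)$. By Fatou's lemma, for a.e. $z$ there is a subsequence along which $S_k(z)\le C(z)$. This proves (i).

The integral defining $h_k^i$ is scale invariant. In the situation of (ii), Fatou's lemma therefore gives
$$\int_{\R^2_+}y^{-n-1}\Big(\int_{B_{y/2}(0,w)}|\nabla_xW\,E_i(a)|^2dX'\Big)dw\le C(z)2^{-i}.$$
Letting $i\to\infty$, we see that $\nabla_xW\,E(a)$ vanishes on an open set. It is harmonic, so it vanishes identically.\fin

We also recall some facts about a bubble $\omega$ and its extension $W_\omega$. By conformal invariance and the regularity theory for $n=1$, both $W_\omega(w)$ and $W_\omega(-1/w)$, with $w=t+iy$, are smooth up to the boundary. So $\omega(\infty)$ exists, and
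\begin{equation}\label{bubdecay}
|\nabla^j(W_\omega-\omega(\infty))|\le C_{\omega,j}(1+|w|)^{-1-j}\qquad(j\ge0).
\end{equation}
Lemma \ref{epsreg} for $n=1$, with $r\to\infty$, gives $L(\omega)\ge c_0(\cN)>0$.

\pf{Proof of the second part of Theorem \ref{main}.}
We fix a line and a subsequence with all the properties above, and a point $a\in\Sigma\cap\ell_z$. We translate so that $a=0$, and write $\kappa=\kappa(a)$, $\bn=\bn(a)$ and $H_r=\{w\in\R^2_+:|w|<r\}$. Functions on $H_r$ are evaluated on the slice $z=0$. Choose $r_0$ so that $\overline{H_{r_0}}$ meets $\Sigma$ only at $0$ and $H_{r_0}$ lies in one of the half balls of Lemma \ref{good}.

\pf{Step 1. Extraction of the bubbles.}
A {\em frame} is a sequence $(t_k,\lambda_k)\to(0,0)$ with $\lambda_k>0$. By monotonicity, the maps $U_k(t_ke+\lambda_kX)$ have energy at most $CR^d$ in $B_R^+$ for large $k$. By the first part of the theorem, a subsequence converges to a bounded solution $W$ of \eqref{weak} with $\Omega=\R^n$. By Lemma \ref{good}(ii),
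$$W(x,y)=W_0(x\cdot\bn/\kappa,\,y/\kappa)$$
for some $W_0$ on $\R^2_+$. The growth bound shows that $W_0$ has finite energy, and test functions of product form show that $W_0$ satisfies \eqref{weak}. Thus $W_0$ is either constant or the extension of a bubble $\omega$. In the second case we say that the frame {\em carries} $\omega$. Then \eqref{blow} holds, and
\begin{equation}\label{sliceen}
\int_{\R^2_+}|\nabla W(0,w)|^2dw=L(\omega)/\kappa .
\end{equation}

Two frames are {\em separated} if they satisfy \eqref{sep}. To a frame $(t_k^j,\lambda_k^j)$ we attach the rectangles
$$K^j_{k,R}=\{(t,y):|t-t_k^j|\le R\lambda_k^j,\ \ \lambda_k^j/R\le y\le R\lambda_k^j\}.$$
On them the rescaled maps converge smoothly. For fixed $R$, the rectangles of separated frames are disjoint for large $k$. By \eqref{sliceconv} and \eqref{sliceen}, pairwise separated frames carrying bubbles $\omega^j$ satisfy $\sum_jL(\omega^j)\le\Theta(a)$. So there are at most $\Theta(a)/c_0$ of them.

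We choose a subsequence and such a family of frames, $j=1,\dots,J$, with $J$ maximal among all subsequences. Let $W^j$ be the corresponding limits. The {\em neck-region} is
$$N_{k,R,r}=H_r\setminus\bigcup_{j}K^j_{k,R}.$$

\pf{Step 2. Claim:}
{\em for every $\eta>0$ there is $R_\eta\ge1$ such that, for $k\ge R_\eta$ and $w=(t,y)\in H_{1/R_\eta}$,}
$$\cA_k(w)>\eta\quad\Longrightarrow\quad(t,\fr_k(w))\in\bigcup_jK^j_{k,R_\eta}.$$
Otherwise, along a subsequence, there are points $w_k=(t_k,y_k)\to0$ with $\cA_k(w_k)>\eta$ such that $(t_k,\fr_k(w_k))$ is separated from all the chosen frames. We have $\fr_k(w_k)\to0$, since otherwise Lemma \ref{epsreg} would bound a subsequence of $\nabla U_k$ near $0\in\Sigma$. So $(t_k,\fr_k(w_k))$ is a frame. By \eqref{Aalpha}, $\alpha_k(t_ke,2\fr_k(w_k))\ge\eta/C$. As $\alpha$ passes to the limit, a subsequence of this frame carries a bubble. This contradicts the maximality of $J$.

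\pf{Step 3. The neck-region is negligible.}
Since $\cA_k$ is bounded, we have
$$|\nabla U_k|^2+|\nabla^2U_k|\le C\cA_k\fr_k^{-2}.$$
Let $r<\min\{r_0,1/R_\eta\}$ and $R\ge R_\eta$. By Lemma \ref{good}(i), the integral of the right side over $H_r\cap\{\cA_k\le\eta\}$ is at most $C\eta^{1/2}$.

Now let $w\in N_{k,R,r}$ with $\cA_k(w)>\eta$. By Step 2, for some $j$ we have
$$|t-t_k^j|\le R_\eta\lambda_k^j,\qquad\lambda_k^j/R_\eta\le\fr_k(w)\le R_\eta\lambda_k^j .$$
Since $y\le\fr_k(w)$ and $w\notin K^j_{k,R}$, it follows that $y<\lambda_k^j/R$. For each $j$, these points form a set of area at most $2R_\eta(\lambda_k^j)^2/R$, on which $\fr_k^{-2}\le R_\eta^2(\lambda_k^j)^{-2}$. Altogether,
$$\limsup_k\int_{N_{k,R,r}}\big(|\nabla U_k|^2+|\nabla^2U_k|\big)dw\le C\eta^{1/2}+CJR_\eta^3/R .$$
Since $\eta$ is arbitrary,
\begin{equation}\label{neck}
\lim_{r\to0,\ R\to\infty}\ \limsup_{k\to\infty}\int_{N_{k,R,r}}\big(|\nabla U_k|^2+|\nabla^2U_k|\big)dw=0 .
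\end{equation}
Combining \eqref{sliceconv}, \eqref{sliceen} and \eqref{neck} gives $\Theta(a)/\kappa=\sum_jL(\omega^j)/\kappa$. This is \eqref{identity}.

\pf{Step 4. Strong convergence.}
Set
$$Z_k(w)=U_k(0,w)-\sum_j\Big[W^j\Big(0,\frac{w-(t_k^j,0)}{\lambda_k^j}\Big)-\omega^j(\infty)\Big].$$
The $L^1$ norm of the Hessian in $w$ is scale invariant, and it is finite for each $W^j(0,\cdot)$ by \eqref{bubdecay}. On $K^j_{k,R}$ we have $\int|\nabla^2Z_k|\to0$. Indeed, the rescaled maps converge smoothly there, and this rectangle is eventually disjoint from $K^i_{k,R'}$ for all $i\ne j$ and all $R'$. On the neck-region we use \eqref{neck} and \eqref{bubdecay}. Hence
$$\lim_{r\to0}\limsup_{k\to\infty}\int_{H_r}|\nabla^2Z_k|\,dw=0 .$$
On $H_{r_0}\setminus H_r$ we have $Z_k\to U_\infty(0,\cdot)$ in $C^2$. The $Z_k$ are uniformly bounded, and the Hessian of $U_\infty(0,\cdot)$ is integrable by Fatou's lemma. Therefore
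$$Z_k\to U_\infty(0,\cdot)\quad\text{in }W^{2,1}(H_{r_0}).$$
This space embeds in $H^1\cap C^0$, and its traces lie in $W^{1,1}$. So \eqref{strong} holds near $a$.

A diagonal argument treats all points of $\Sigma\cap\ell_z$ with one subsequence. Away from these points the convergence is smooth, and by \eqref{bubdecay} the bubbles attached to $a$ tend to zero smoothly away from $a$. This proves \eqref{strong}.\fin

\pf{Proof of the third part of Theorem \ref{main}.}
At $\cH^d$-a.e. $a\in\Sigma$ we have $\bn(a)\cdot e_i\ne0$ for some $i\le n$. By \eqref{area}, a null family of lines parallel to $e_i$ meets $\{\bn\cdot e_i\ne0\}$ in an $\cH^d$-null set. So we may apply the second part with $e=e_1,\dots,e_n$.\fin

\pf{Proof of Corollary \ref{sphere}.}
We transplant the extension of a bubble conformally to the unit disc. Its Hopf differential vanishes, because the radial and angular derivatives are orthogonal on the boundary. So it is a proper branched minimal disc in the unit ball, meeting the sphere orthogonally. By the theorem of Fraser and Schoen \cite{FS}, the image of such a disc is an equatorial plane disc. Up to an isometry the map is thus a finite Blaschke product, and its energy is $2\pi$ times its degree. We conclude by \eqref{identity}.\fin

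\appendix
\section{Decay estimate: Proof of Lemma \ref{decay}}

By scaling we take $x=0$ and $r=1$. Suppose that $\theta(x',s)\le\eps_0$ for some $|x'|<1/2$ and $2<s<3$. Then Lemma \ref{epsreg} gives $\theta(0,\rho)\le C\rho^2$ for $\rho\le1/2$. We fix $\rho_0\le1/48$ with $C\rho_0^2\le\eps_0$. The hypothesis $\theta(0,\rho)>\eps_0$ then forces $\theta(x',s)>\eps_0$ for all such $(x',s)$. As $B_1\subset B_s(x')\subset B_4$, we obtain
\begin{equation}\label{betaM}
\beta(0,1)\le C_1M(0,1),\qquad C_1=C_1(n,p).
\end{equation}

Fix $\rho\le\rho_0$ and $\Lambda$, and suppose that no $\delta$ works. Then there are solutions $U_k$ with $\theta_k(0,4)\le\Lambda$ and
$$\theta_k(0,\rho)>\eps_0,\qquad\beta_k(0,1)\to0,\qquad\beta_k(0,\rho)>C_0\rho M_k(0,1).$$
Put $\delta_k=\beta_k(0,1)+M_k(0,1)>0$. Since $\rho\beta_k(0,\rho)\le\beta_k(0,1)$, we have $\delta_k\to0$. We shall prove that, along a subsequence,
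\begin{equation}\label{goal}
\limsup_k\beta_k(0,\rho)/\delta_k\le C_2\rho,\qquad C_2=C_2(n).
\end{equation}
By \eqref{betaM}, this is a contradiction if $C_0=2C_2(1+C_1)$.

Because $\mu_k(B_\rho)>\eps_0\rho^d$, an optimal plane for $\beta_k(0,1)$ passes within distance $2\rho$ of the centre for large $k$. After a rigid motion of $\R^n$, this plane is $P=\{w=0\}$ and the old centre is a point $c_k$ with $|c_k|\le2\rho$. Write $B=B_{1/4}$. From $B_{3/4}\subset B_1(c_k)$ and \eqref{cacc} we get
\begin{equation}\label{basic}
\int_{B_{3/4}}|w|^2d\mu_k\le\delta_k^2,\qquad\int_{B^+}|\nabla_zU_k|^2\le C\delta_k^2 .
\end{equation}

\pf{Step 1. The limit measures.}
Along a subsequence, $\mu_k\rightharpoonup\mu_0$ in $B$, with $\mu_0$ supported in $P$. Testing \eqref{stat} with $\zeta e_i$, $i\le d$, and using \eqref{basic}, we find $\partial_i\mu_0=0$. So $\mu_0=\Theta_0\cH^d\res P$ with $\Theta_0$ constant. We have $\Theta_0>0$, since $\mu_k(\overline{B_{3\rho}})\ge\eps_0\rho^d$.

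By \eqref{basic} we may assume that $\delta_k^{-1}t\,\mu_k$ and $\delta_k^{-2}|w|^2\mu_k$ converge in $B$. By the Cauchy--Schwarz inequality the first limit is $f\mu_0$, with $\int f^2d\mu_0\le1$. We write the second limit as $f^2\mu_0+\sigma$. For every continuous $g$,
\begin{equation}\label{expand}
\delta_k^{-2}\big((t-\delta_kg)^2+y^2\big)\mu_k\rightharpoonup(f-g)^2\mu_0+\sigma .
\end{equation}
Letting $g\to f$ in $L^2(\mu_0)$ shows that $\sigma\ge0$. Also $\sigma(B)\le1$.

Let $g_k(z)\to g(z)$ be affine functions, let $a_k\to1$, and let $P_k=\{a_kt=\delta_kg_k(z)\}$. The same expansion gives
\begin{equation}\label{planes}
\delta_k^{-2}\dist(\cdot,P_k)^2\mu_k\rightharpoonup(f-g)^2\mu_0+\sigma .
\end{equation}

\pf{Step 2. The function $f$ is harmonic in $\{|z|<1/8\}$.}
Let $\psi\in C_c^\infty(\{|z|<1/8\})$, and let $\phi(|w|)$ be a cutoff supported in $\{|w|<1/8\}$ and equal to $1$ near $0$. We test \eqref{stat} with $\phi\,(t\nabla\psi-\psi e_n)$. The symmetric part of the derivative of $t\nabla\psi-\psi e_n$ is $tD^2\psi$. By \eqref{basic}, the terms containing $\phi'$ or $|\nabla_zU_k|^2$ are $O(\delta_k^2)$. Thus
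$$\int\phi\,t\,\Delta\psi\,d\mu_k=O(\delta_k^2).$$
Dividing by $\delta_k$, we get $\int f\Delta\psi\,d\mu_0=0$.

\pf{Step 3. We have $\sigma(P\cap B_{1/8})=0$.}
Let ${\mathcal T}$ be the set of pairs $(x,s)$ with $B_s(x)\subset B$ and $\dist(x,P)<s/2$. For such pairs put
$$b(x,s)=\liminf_k\beta_k(x,s)/\delta_k .$$
If $(x,s)\in{\mathcal T}$, then $\theta_k(x,s)>\eps_0$ for large $k$. Otherwise Lemma \ref{epsreg} would bound a subsequence of $\nabla U_k$ in $B^+_{s/2}(x)$, where the singular measure $\mu_0$ has positive mass. So $M_k(c_k,1)\le\delta_k$ and Fatou's lemma give
\begin{equation}\label{fatou}
\iint_{\mathcal T}s^{p/2}b(x,s)^p\,\frac{dx\,ds}{s^2}\le1 .
\end{equation}
By Lemma \ref{mono}(ii) and \eqref{basic}, we have $s\beta_k(x,s)\le\frac12\beta_k(x,\frac12)\le C\delta_k$. Hence $sb(x,s)\le C$ on ${\mathcal T}$.

Fix $(x,s)\in{\mathcal T}$, and take a subsequence realizing $b(x,s)$. We write optimal planes for $\beta_k(x,s)$ as $P_k=\{a_kt=\delta_kg_k(z)\}$, with $g_k$ affine, $a_k\ge0$ and $a_k^2+\delta_k^2|\nabla g_k|^2=1$. Then $\int_{B_s(x)}(a_kt/\delta_k-g_k)^2d\mu_k$ is bounded, and by \eqref{basic} so is $\int_{B_s(x)}g_k^2\,d\mu_k$.

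Since $\mu_k\rightharpoonup\Theta_0\cH^d\res P$ and $P$ meets $B_s(x)$, the coefficients of $g_k$ are bounded. Thus $a_k\to1$, and \eqref{planes} applies along a further subsequence. It yields
$$s^{-d}\sigma(B_s(x))\le(sb(x,s))^2\le C(sb(x,s))^p .$$
Together with \eqref{fatou}, this gives
$$\iint_{\mathcal T}s^{-d-p/2}\sigma(B_s(x))\,\frac{dx\,ds}{s^2}\le C .$$
If $x'\in P\cap B_{1/8}$, $s<1/16$ and $x\in D_{s/2}(x')$, then $(x,s)\in{\mathcal T}$ and $x'\in B_s(x)$. Consequently
$$\sigma(P\cap B_{1/8})\int_0^{1/16}s^{-1-p/2}ds\le C,$$
and the integral diverges. This proves Step 3.

\pf{Step 4. The linearized map.}
On compact subsets of $B\setminus P$, the mass of $\mu_k$ is $O(\delta_k^2)$. By Lemma \ref{epsreg} and interior estimates, $|\nabla U_k|+|\nabla^2U_k|=O(\delta_k)$ on their upper halves. By connectedness, there are points $q_k\in\cN$ such that $U_k-q_k=O(\delta_k)$ there, and we may assume $q_k\to q$. So the reflections \eqref{refl} are defined on these sets for large $k$, and $\Delta\tilde U_k=O(\delta_k^2)$. Along a subsequence,
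$$(\tilde U_k-q_k)/\delta_k\to V\quad\text{in }C^1_{loc}(B\setminus P),\qquad\Delta V=0\quad\text{in }B\setminus P .$$
The values $V(x,\pm y)$ are related by the orthogonal map $2D\pi_\cN(q)-I$. Away from $P$ we have $\sigma=|w|^2|\nabla V|^2dX\res\{y>0\}$. Hence
\begin{equation}\label{Vbounds}
\int_B|w|^2|\nabla V|^2\le2,\qquad\int_B|\nabla_zV|^2\le C .
\end{equation}

Let $\chi_s(|w|)$ be a standard cutoff, vanishing for $|w|\le s$ and equal to $1$ for $|w|\ge2s$. Let $S_s=\{s<|w|<2s\}$.

\pf{Claim 1:}
{\em $|\partial_\vartheta V|/|w|$ is locally bounded in $B$.}

The function $G=\partial_\vartheta V$ is harmonic off $P$, belongs to $L^2(B)$, and has zero mean on every circle around $P$. Let $\zeta\in C_c^\infty(B)$, and let $\bar\zeta$ be its average over the rotations of $w$. Then $\int G\Delta\bar\zeta=0$ and $\zeta-\bar\zeta=O(|w|)$. Therefore
$$0=\int G\,\Delta\big(\chi_s(\zeta-\bar\zeta)\big)=\int\chi_sG\,\Delta(\zeta-\bar\zeta)+O\big(\|G\|_{L^2(S_s\cap B)}\big).$$
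Letting $s\to0$ gives $\int G\Delta\zeta=0$. So $G$ is smooth in $B$. It vanishes on $P$ because its circular means vanish, and Claim 1 follows.

\pf{Claim 2:}
{\em for every compact $K\subset\{|z|<1/8\}$,}
\begin{equation}\label{shell}
\lim_{s\to0}\int_{S_s\cap\{z\in K\}}|\nabla V|^2=0 .
\end{equation}

Let $g$ be affine and $\psi\in C_c^\infty(\{|z|<1/8\})$. For small $s$, let $\phi$ be equal to $1$ on $[0,s]$, to $0$ on $[2s,\infty)$, and affine in between. We apply \eqref{poho} to $U_k$ and to the plane $\{t=\delta_kg(z)\}$, in adapted coordinates which converge to $(z,w)$. We drop the first term, divide by $\delta_k^2$ and let $k\to\infty$. By \eqref{planes},
$$\int_{S_s}\psi^2|\nabla V|^2\le C\int_{S_s}\psi^2\Big(|\nabla_zV|^2+\frac{|\partial_\vartheta V|^2}{|w|^2}\Big)+C\int|\nabla\psi|^2\phi\,\big((f-g)^2d\mu_0+d\sigma\big).$$
As $s\to0$, the first integral on the right tends to zero by \eqref{Vbounds} and Claim 1. The integral against $\sigma$ tends to zero by Step 3. Thus
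$$\limsup_{s\to0}\int_{S_s}\psi^2|\nabla V|^2\le C\int|\nabla\psi|^2(f-g)^2d\mu_0 .$$
If $d=0$, the right side is zero and we are done. If $d\ge1$, we cover $K$ by $O(r^{-d})$ discs of small radius $r$. For each disc, let $\psi$ be a cutoff equal to $1$ on it and supported in its double. Let $g$ be the first order Taylor polynomial of $f$ at its centre. Since $f$ is smooth, each right side is $O(r^{d+2})$. Summing over the discs and letting $r\to0$ proves Claim 2.

\pf{Step 5. Conclusion.}
By \eqref{shell} and H\"older's inequality, $\int_{S_s\cap\{z\in K\}}|\nabla V|=o(s)$. So $\nabla V\in L^1_{loc}(B_{1/8})$, and $|\nabla V||\nabla\chi_s|\to0$ in $L^1_{loc}(B_{1/8})$. Multiplying test functions by $\chi_s$, we see that the field $\nabla V$ is divergence free and curl free across $P$. It is therefore harmonic in $B_{1/8}$. The local maximum estimate with exponent $1/2$, H\"older's inequality and \eqref{Vbounds} give
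$$\sup_{B_{1/16}}|\nabla V|\le C\Big(\int_{B_{1/8}}|\nabla V|^{1/2}\Big)^2\le C(n).$$
With Step 3, this yields $\sigma(\overline{B_{3\rho}})\le C(n)\rho^{d+4}$.

The harmonic function $\sqrt{\Theta_0}\,f$ has $L^2$ norm at most $1$. If $g$ is the first order Taylor polynomial of $f$ at $0$, it follows that
$$\int_{\overline{B_{3\rho}}}(f-g)^2d\mu_0\le C(n)\rho^{d+4}.$$
Finally we use $\{t=\delta_kg(z)\}$ as a competitor plane in $B_\rho(c_k)\subset B_{3\rho}$. By \eqref{planes},
$$\limsup_k\frac{\beta_k(c_k,\rho)^2}{\delta_k^2}\le\rho^{-d-2}\Big(\int_{\overline{B_{3\rho}}}(f-g)^2d\mu_0+\sigma(\overline{B_{3\rho}})\Big)\le C(n)\rho^2 .$$
This is \eqref{goal} in the new coordinates, and Lemma \ref{decay} is proved.\fin

\end{document}
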